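\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathbb O}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\lc}{\operatorname{lc}}

\title[Creative telescoping for arbitrary linear systems]{A decision
procedure for creative telescoping in arbitrary linear systems}
\author{Claude}
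\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1978, Gosper showed how to decide whether a hypergeometric term has an
antidifference of the same kind. Zeilberger's creative telescoping extends
this to definite sums. Kauers, and later Chyzak, Kauers and Salvy, carried
creative telescoping over to Stirling numbers, polylogarithms and other
non-holonomic functions, but their procedures are searches which in general
cannot certify that nothing more is to be found. We give an algorithm which,
for every linear system of differential, difference and $q$-difference
equations with rational coefficients, computes generators for all telescopers
with respect to one variable, together with certificates. No finiteness or
growth condition is imposed on the system. Consequently indefinite
summability, indefinite integrability and the existence of telescopers are
decidable for all such systems. As a special case we obtain complete versions
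of the algorithms of Gosper and Zeilberger for hypergeometric multiples of
Stirling and Eulerian numbers.
\end{abstract}

\maketitle

\section{Introduction}

Gosper \cite{Go} gave an algorithm which decides whether a hypergeometric
term $f(k)$ equals $g(k+1)-g(k)$ for a rational multiple $g$ of $f$.
Zeilberger \cite{Ze} made it a tool for definite sums by searching for
identities
\begin{equation}\label{eq:zeil}
 c_0(n)f(n,k)+\dots+c_s(n)f(n+s,k)=g(n,k+1)-g(n,k).
\end{equation}
The operator on the left is called a \emph{telescoper}, and $g$ is its
\emph{certificate}. Zeilberger's search need not stop, and Abramov \cite{Ab}
determined exactly when it does. For hypergeometric terms one can therefore
prove that an identity \eqref{eq:zeil} does not exist.

A more general function $f(\bx,t)$ is described by a left ideal $I$ of
annihilating operators in an algebra $\OO$ of derivations, shifts and
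$q$-shifts with rational coefficients \cite{CS}. Let $\Delta$ be the
derivation or difference operator in $t$, and let $R$ be the subalgebra of
operators in $\bx$ alone. The telescopers form the \emph{telescoping ideal}
\begin{equation}\label{eq:T}
 \T(I)=R\cap(I+\Delta\OO).
\end{equation}
The case $1\in\T(I)$ is that of indefinite summation or integration. The
difficulty in \eqref{eq:T} is that $I$ is a left ideal, whereas $\Delta\OO$
is a right ideal.

Most is known when $I$ is \emph{$\partial$-finite}, that is, when $\OO/I$ has
finite dimension over the rational functions. Chyzak \cite{Ch} extended
Zeilberger's search to this case. Following work of Bostan, Chyzak, Lairez
and Salvy \cite{BCLS} on integrals, Brochet and Salvy obtained the following
result for sums.

\begin{theorem}[{\cite[Theorem 1]{BS}}]\label{thm:BS}
There is a procedure which, given a $\partial$-finite ideal $I$ and a cyclic
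vector of $\OO/I$ for the shift in $t$, terminates if and only if $\T(I)$ is
$\partial$-finite, and then returns generators of $\T(I)$.
\end{theorem}

Abramov's criterion has been extended to mixed hypergeometric terms
\cite{CCFFL} and to P-recursive sequences \cite{Du}. Chen, Kauers and
Koutschan \cite[Section 5]{CKK} asked for its analogue for general
$\partial$-finite ideals.

Many classical sequences are not $\partial$-finite. Graham, Knuth and
Patashnik \cite[Exercise 6.95]{GKP} posed the research problem of extending
the Gosper--Zeilberger algorithm to terms involving Stirling numbers. Kauers
\cite{Ka} responded with a sufficient condition for the existence of
telescopers and with efficient algorithms for finding them. Chyzak, Kauers
and Salvy then treated ideals of any Hilbert dimension. They introduced the
\emph{polynomial growth} of an ideal, which measures the degrees in $t$ of
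normal forms, and proved the following bound.

\begin{theorem}[{\cite[Theorem 3]{CKS}}]\label{thm:CKS}
If $I$ has dimension $\delta$ and polynomial growth $\pi$, and if
$\delta+\pi\geq1$, then $\T(I)$ has dimension at most $\delta+\pi-1$.
\end{theorem}

This guarantees that a search succeeds in many cases. However, the condition
is only sufficient, and computing $\pi$ was itself left open; see also
\cite[Problem 14]{CK}. Moreover, when $\OO/I$ has infinite dimension, the
order of the certificate is unknown even if the telescoper is given. To our
knowledge no general method was available which decides whether $1\in\T(I)$,
whether $\T(I)=0$, or whether the telescopers found so far generate $\T(I)$.

In this paper we settle these three questions. Theorem~\ref{thm:main} gives
an algorithm which always terminates and computes generators of $\T(I)$, with
certificates, for \emph{every} left ideal $I$. It allows any number of
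parameters $\bx$ and any mixture of derivations, shifts and $q$-shifts. We
treat one summation or integration variable, and we make no claim about
running time.

The proof has three parts. We first show that certificates may be taken
polynomial in $t$, provided that all polynomial relations in $I$ are known.
We then find these relations. For this we admit negative powers of the
shifts, so that the lattice of shifts can be given a basis adapted to each
denominator. Finally we bound the degree in $t$. The last two parts rest on a
single lemma on leading coefficients, Lemma~\ref{lem:key}.

The degree bound is modelled on the restriction and integration algorithms of
Oaku \cite{Oa} and Oaku and Takayama \cite{OT}. These use the integer roots of
a $b$-function, which a non-holonomic module need not have; we use the roots
of leading coefficients instead. Finding polynomial relations is a
contraction problem. For differential operators it was solved by Tsai
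\cite{Ts}, and for ordinary Ore operators by Zhang \cite{Zh}; see also
\cite{Br} for the partial version that arises in integration. We prove what
we need directly.

Section~\ref{sec:alg} contains the algebraic preparations and
Section~\ref{sec:tel} the algorithm. In Section~\ref{sec:stir} we specialize
to Stirling and Eulerian numbers.

\section{Algebras of operators}\label{sec:alg}

\subsection{The telescoping module}
Throughout, $C$ is a field of rational functions in finitely many parameters
over an algebraic number field, and $q$ is one of these parameters. Over $C$
one can factor polynomials, compute radicals of polynomial ideals and
recognize powers of $q$. Let $\bx=(x_1,\dots,x_d)$ with $d\geq0$, let $t=x_0$
be a further variable, and put $F=C(\bx)$. All modules are left modules, and
submodules are given by finitely many generators.

\begin{definition}\label{def:O}
Let $\OO$ be the algebra generated by $F(t)$ and pairwise commuting elements
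$\partial_0,\dots,\partial_d$, where each $\partial_i$ satisfies one of the
following rules for all $u\in F(t)$:
\begin{subequations}
\begin{align}
 \partial_i\,u&=u\,\partial_i+\partial u/\partial x_i,\label{eq:der}\\
 \partial_i\,u&=u|_{x_i\mapsto x_i+1}\,\partial_i,\label{eq:shift}\\
 \partial_i\,u&=u|_{x_i\mapsto qx_i}\,\partial_i.\label{eq:qshift}
\end{align}
\end{subequations}
In the cases \eqref{eq:shift} and \eqref{eq:qshift} we also adjoin
$\partial_i^{-1}$. Let $R$ be the subalgebra generated by $F$ and by
$\partial_1,\dots,\partial_d$ and their inverses, where these exist. Let
$\PP$ be the subalgebra of $\OO$ of operators with coefficients in $F[t]$.
\end{definition}

Put $\Delta=\partial_0$ if $\partial_0$ is a derivation, and
$\Delta=\partial_0-1$ otherwise. Both $t$ and $\Delta$ commute with $R$.
Hence, for a submodule $I\subseteq\OO^r$, the set
\[
 \T(I)=R^r\cap(I+\Delta\OO^r)
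\]
is an $R$-module, the \emph{telescoping module} of $I$. A \emph{certificate}
for $P\in\T(I)$ is an element $Q\in\OO^r$ with $P-\Delta Q\in I$.

\begin{remark}
Theorems~\ref{thm:BS} and~\ref{thm:CKS} were stated in the subalgebras
$\OO^+$ and $R^+$ without negative powers. If $I^+$ is a left ideal of
$\OO^+$, then
\[
 \T(\OO I^+)=R\cdot\bigl(R^+\cap(I^++\Delta\OO^+)\bigr).
\]
Indeed, left multiplication by a monomial in the shifts removes all negative
powers from a relation $P-\Delta Q\in\OO I^+$. If $\partial_0$ occurs in this
monomial, it can be dropped from the telescoper because
$\partial_0^m-1\in\Delta\OO^+$. Thus the two conventions give the same
telescopers up to translation.
\end{remark}

\subsection{Leading coefficients}
Several auxiliary algebras will occur. They all belong to the following
class.

\begin{definition}
Let $\bz$ be a finite, possibly empty, list of variables. Let
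$\delta_1,\dots,\delta_a$ be derivations and $\tau_1,\dots,\tau_b$
automorphisms of $F[\bz]$, all $C$-linear and pairwise commuting. Assume that
$\delta_i(y)\in C$ and $\tau_j(y)\in C^*y+C$ for every variable $y$ in $\bx$
or $\bz$. Adjoin to $F[\bz]$ pairwise commuting elements $D_i$ and $E_j$ with
\[
 D_iu=uD_i+\delta_i(u),\qquad E_ju=\tau_j(u)E_j\qquad(u\in F[\bz]),
\]
and adjoin the inverses of some of the $E_j$. We call the resulting algebra
\emph{admissible}.
\end{definition}

An admissible algebra $B$ has the $F$-basis of monomials
$\bz^\alpha D^\beta E^w$, where $w\in\Z^b$ and $w_j\geq0$ unless $E_j$ is
inverted. We call $w$ the \emph{weight} of the monomial and write
$\tau^w=\tau_1^{w_1}\cdots\tau_b^{w_b}$. The algebras $R$ and $\PP$ are
admissible.

Let $\widetilde B$ be the admissible algebra without inverses in which each
$E_j^{-1}$ is replaced by a new generator $\bar E_j$, acting through
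$\tau_j^{-1}$ and having the weight of $E_j^{-1}$. Then $B$ is the quotient
of $\widetilde B$ by the central elements $E_j\bar E_j-1$. The algebra
$\widetilde B$ is a solvable polynomial ring, and we use the following
standard facts \cite{BGV,CS,Kr}. It is left noetherian. For every monomial
order one can compute a Gr\"obner basis of a submodule of $\widetilde B^r$,
as well as normal forms and syzygies. It follows that $B$ is left noetherian,
that membership in a submodule of $B^r$ is decidable, and that kernels,
intersections and eliminations can be computed over $B$.

Fix a set $\E\subseteq\{1,\dots,b\}$ and put $|w|=\sum_{j\in\E}|w_j|$. The
\emph{degree} of an element of $B^r$ is the largest value of $|w|$ over the
weights of its monomials, with $\deg0=-\infty$. The elements of $B$ of degree
at most $0$ form an admissible algebra $B_0$. The monomials $E^w$ with $w$
supported in $\E$ are a basis of $B$ over $B_0$.

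The next lemma says where a prime $p$ can be cancelled modulo a submodule.
The use of leading coefficients for this purpose goes back, in the
commutative case, to Gianni, Trager and Zacharias \cite{GTZ}.

\begin{lemma}\label{lem:key}
Let $z$ be one of the variables $\bz$, and let $J\subseteq B^r$ be a
submodule. One can compute $g_1,\dots,g_s\in J$ and a nonzero polynomial
$c\in F[z]$ with the following properties.
\begin{enumerate}
\item[(a)] Every element of $J$ of degree at most $m$ is a $B_0$-linear
combination of the finitely many elements $E^wg_i$ with $w$ supported in $\E$
and $|w|\leq m$.
\item[(b)] Every class in $B^r/J$ has a representative $u$, called
\emph{reduced}, for which the following holds. Suppose that $p\in F[z]$ is
irreducible and that $pu+u'\in J$ for some $u'$ with $\deg u'<\deg u$. Then
$u$ has a monomial whose weight $w$ satisfies
\[
 |w|=\deg u\qquad\text{and}\qquad p\mid\tau^w(c).
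\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde J\subseteq\widetilde B^r$ be the preimage of $J$. We lift
elements of $B^r$ to $\widetilde B^r$ by writing $\bar E_j$ for $E_j^{-1}$.
A monomial of $\widetilde B^r$ has the form $z^k\mu$, where $\mu$ is a
monomial in the other generators times a standard basis vector. Order the
monomials first by their total degree in the $E_j$ and $\bar E_j$ with
$j\in\E$, then by a lexicographic order on $\mu$, and last by $k$. Compute a
Gr\"obner basis $\tilde g_1,\dots,\tilde g_s$ of $\widetilde J$, and let
$g_i$ be the image of $\tilde g_i$. Since the order refines the degree,
division by this basis proves (a).

Write a nonzero element of $\widetilde B^r$ as $\sum_\mu u_\mu\mu$ with
$u_\mu\in F[z]$. Call the largest $\mu$ which occurs its \emph{head}, and the
corresponding $u_\mu$ its \emph{head coefficient}. Let $\tilde g_i$ have head
$\mu_i$ of weight $w_i$ and head coefficient $c_i$, and put
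\[
 c=\prod_{i=1}^s\tau^{-w_i}(c_i).
\]
Let $\nu$ be a monomial of $\widetilde B$ of weight $v$ which is free of $z$.
By the commutation rules, the head of $\nu\tilde g_i$ is obtained by adding
the exponents of $\nu$ and $\mu_i$, and its head coefficient lies in
$C^*\tau^v(c_i)$.

We take the normal forms as reduced representatives. No monomial of a normal
form is divisible by $E_j\bar E_j$, so a normal form is the lift of its image
in $B^r$. Let $u$, $u'$ and $p$ be as in (b), and let $u$ have head $\mu$ of
weight $w$. Then $|w|=\deg u$. The element $pu+u'$ of $\widetilde J$ has head
$\mu$ and head coefficient $pu_\mu$.

The head coefficients of the elements of $\widetilde J$ with head $\mu$,
together with $0$, form a nonzero ideal $(\gamma)$ of $F[z]$. The monomial
$z^{\deg_z\gamma}\mu$ is divisible by the leading monomial of some
$\tilde g_i$. Hence $\deg_zc_i\leq\deg_z\gamma$, and some $\nu\tilde g_i$ has
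head $\mu$. Its head coefficient is a multiple of $\gamma$, and therefore
\[
 \gamma\in F^*\,\tau^{w-w_i}(c_i).
\]
Since $u$ is a normal form, we have $\deg_zu_\mu<\deg_z\gamma$. Thus $\gamma$
divides $pu_\mu$ but not $u_\mu$. It follows that $p$ divides $\gamma$, and
hence $\tau^w(c)$.
\end{proof}

\subsection{Translates of a polynomial}
In this subsection $\tau_1,\dots,\tau_b$ are the substitutions belonging to
the shifts and $q$-shifts among $\partial_0,\dots,\partial_d$. We call an
irreducible polynomial $p\in F[t]$ \emph{regular} unless $\partial_0$ is a
$q$-shift and $p\in F^*t$. Put
\[
 H_p=\{w\in\Z^b:\tau^w(p)\in F^*p\}.
\]
Part (a) of the following lemma is a version of the known test for shift
equivalence \cite{Gr,KS}.

\begin{lemma}\label{lem:orbit}
Let $p,p'\in F[t]$ be irreducible.
\begin{enumerate}
\item[(a)] The set $\{w\in\Z^b:\tau^w(p')\in F^*p\}$ consists of the integer
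solutions of a computable system of linear equations over $\Q$. It is empty
or a coset of $H_p$, and $H_p$ is a direct summand of $\Z^b$.
\item[(b)] If $p$ is regular, one can compute an element of $F^*p$ which is
fixed by $\tau^w$ for all $w\in H_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale $p$ and $p'$ to be irreducible in $C[\bx,t]$. By Gauss's lemma the
condition in (a) becomes $\tau^w(p')=\lambda p$ with $\lambda\in C^*$. Let
$\by$ be the variables which carry a $q$-shift, and write
$p=\sum p_\alpha\by^\alpha$ and $p'=\sum p'_\alpha\by^\alpha$ with
coefficients free of $\by$. We may assume that the same exponents $\alpha$
occur in both, since otherwise the set is empty. Split $w=(u,v)$ into its
shift part and its $q$-shift part. Shifts preserve leading coefficients for a
lexicographic order. So the condition says that, for all $\alpha$ which
occur,
\begin{equation}\label{eq:split}
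 q^{v\cdot\alpha}\,\frac{\lc p'_\alpha}{\lc p_\alpha}=\lambda
 \qquad\text{and}\qquad
 \frac{\tau^{(u,0)}(p'_\alpha)}{\lc p'_\alpha}=\frac{p_\alpha}{\lc p_\alpha}.
\end{equation}
After eliminating $\lambda$, the first equations are either unsolvable or
linear in $v$. The second equations are polynomial in $u$. Over the algebraic
closure of $C$, their solution set is empty or a coset of a closed subgroup of
a vector space. In characteristic zero such a subgroup is a linear subspace.
Hence the radical of the ideal of these equations is generated by polynomials
of degree at most one, which we can compute. Expanding their coefficients in
a basis over $\Q$ gives the required system. For $p'=p$ the system is
homogeneous, so that $\Z^b/H_p$ is torsion-free. This proves (a).

If $p$ is regular, some monomial $\by^\alpha$ occurring in $p$ is free of
$t$. For $p'=p$ and $w\in H_p$, \eqref{eq:split} gives
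$\lambda=q^{v\cdot\alpha}$. Thus $p/\by^\alpha$ has the property stated in
(b).
\end{proof}

\section{Computing all telescopers}\label{sec:tel}

\subsection{Polynomial coefficients}
Let $B$ be admissible. Let $W=B\langle X,Y\rangle$ be obtained by adjoining
two elements which commute with $B$ and satisfy either
\begin{subequations}\label{eq:W}
\begin{align}
 YX&=XY+1\label{eq:weyl}\\
\intertext{or}
 (Y+1)X&=qX(Y+1).\label{eq:qweyl}
\end{align}
\end{subequations}
In the second case we also adjoin $X^{-1}$. In both cases $W$ has the
$B$-basis $Y^jX^m$, and so
\begin{equation}\label{eq:direct}
 W^r=\Bigl(\bigoplus_mX^mB^r\Bigr)\oplus YW^r.
\end{equation}
Here and below $m$ ranges over $\N_0$ in case \eqref{eq:weyl} and over $\Z$
in case \eqref{eq:qweyl}.

\begin{proposition}\label{prop:bound}
For every submodule $J\subseteq W^r$ one can compute $a_1,\dots,a_n\in J$
such that
\[
 J\cap(B^r+YW^r)\subseteq Ba_1+\dots+Ba_n+YJ.
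\]
\end{proposition}

\begin{proof}
Let $f_1,\dots,f_k$ generate $J$. We define an element $\vartheta$, a
subalgebra $U$ and an integer $e$ as follows.

In case \eqref{eq:weyl} put $\vartheta=YX$, so that
$X\vartheta=(\vartheta-1)X$. Let $U$ be generated by $B$, $\vartheta$ and
$X$. Since $X^jY^j$ is a polynomial in $\vartheta$, we can choose $e\geq0$
with $X^ef_l\in U^r$ for all $l$.

In case \eqref{eq:qweyl} put $\vartheta=Y$, so that
$X\vartheta=(q^{-1}\vartheta+q^{-1}-1)X$. Let $U=W$ and $e=0$.

In both cases $U$ is admissible, with $\vartheta$ as an additional variable
$z$ and with $X$ as an additional generator $E_j$. Moreover,
\begin{equation}\label{eq:directU}
 U^r=\Bigl(\bigoplus_mX^mB^r\Bigr)\oplus\vartheta U^r,
 \qquad\vartheta\in YW.
\end{equation}
Let $J'=\sum_lUX^ef_l\subseteq J$, and let $V$ be the $B$-module generated by
the $X^if_l$ with $0\leq i<e$. By \eqref{eq:direct},
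\begin{equation}\label{eq:Jsum}
 J=V+J'+YJ.
\end{equation}
Choose $m_0\geq0$ with $V\subseteq\sum_{|m|\leq m_0}X^mB^r+YW^r$.

Apply Lemma~\ref{lem:key} to $J'\subseteq U^r$, with $z=\vartheta$ and with
the degree counting only the exponent of $X$. We obtain $g_1,\dots,g_s\in J'$
and $c\in F[\vartheta]$. Consider a weight $w$ whose component belonging to
$X$ is $m$. The other automorphisms fix $C$ and $\vartheta$. Therefore
$\vartheta$ divides $\tau^w(c)$ if and only if
\[
 c(-m)=0\quad\text{in case \eqref{eq:weyl}},\qquad
 c(q^{-m}-1)=0\quad\text{in case \eqref{eq:qweyl}}.
\]
This happens for finitely many $m$, which we find by factoring $c$. Choose
$m_1\geq m_0$ such that all of them satisfy $|m|\leq m_1$. We claim that the
elements
\[
 X^if_l\quad(0\leq i<e)\qquad\text{and}\qquad X^mg_j\quad(|m|\leq m_1)
\]
have the required property.

Let $a\in J\cap(B^r+YW^r)$. By \eqref{eq:Jsum} there is $a^\circ\in J'$ with
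$a-a^\circ\in V+YJ$. Comparing \eqref{eq:direct} and \eqref{eq:directU}, we
can write
\[
 a^\circ=\vartheta u+u',\qquad u,u'\in U^r,\quad\deg u'\leq m_0.
\]
Replace $u$ by its reduced representative modulo $J'$. This changes $a^\circ$
by an element of $\vartheta J'$, which lies in both $J'$ and $YJ$. If now
$\deg u>m_1$, then Lemma~\ref{lem:key}(b) with $p=\vartheta$ contradicts the
choice of $m_1$. Hence $\deg a^\circ\leq m_1$. By Lemma~\ref{lem:key}(a),
$a^\circ$ is a $B[\vartheta]$-linear combination of the $X^mg_j$ with
$|m|\leq m_1$. Modulo $\vartheta J'$ it is therefore a $B$-linear combination
of them.
\end{proof}

\begin{corollary}\label{cor:poly}
For every submodule $J\subseteq W^r$ one can compute
\begin{enumerate}
\item[(a)] generators $P$ of the $B$-module $B^r\cap(J+YW^r)$, each with an
element $Q\in W^r$ such that $P-YQ\in J$;
\item[(b)] generators of the $B$-module $\{g\in W^r/J:Yg=0\}$.
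\end{enumerate}
\end{corollary}

\begin{proof}
Write the elements of Proposition~\ref{prop:bound} as
$a_i=\sum_mX^ma_{i,m}+Yb_i$ with $a_{i,m}\in B^r$ and $b_i\in W^r$. Suppose
that $P\in B^r$ and $Q\in W^r$ satisfy $P-YQ\in J$. Then
$P-YQ\in\sum_i\beta_ia_i+YJ$ for some $\beta_i\in B$. We compare components
in \eqref{eq:direct} and cancel $Y$, which acts injectively on $W^r$. This
gives
\begin{equation}\label{eq:syz}
 \sum_i\beta_ia_{i,m}=0\quad(m\neq0),\qquad
 P=\sum_i\beta_ia_{i,0},\qquad
 Q\equiv-\sum_i\beta_ib_i\pmod J.
\end{equation}
Conversely, \eqref{eq:syz} implies $P-YQ\in J$. The first equations in
\eqref{eq:syz} are a finite linear system over $B$, and generators of its
solution module give (a). Adding the equation $P=0$ gives (b).
\end{proof}

\subsection{Removing denominators}
Put $\A=\PP[t^{-1}]$ if $\partial_0$ is a $q$-shift, and $\A=\PP$ otherwise.
We first show that certificates can be chosen in $\A^r$.

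\begin{lemma}\label{lem:lattice}
For every submodule $I\subseteq\OO^r$ we have
\[
 \T(I)=R^r\cap\bigl((I\cap\A^r)+\Delta\A^r\bigr).
\]
\end{lemma}

\begin{proof}
The right side is contained in the left side. Let $P-\Delta Q\in I$ with
$P\in R^r$, and let $g$ be the class of $Q$ in the $\A$-module
$\OO^r/(I+\A^r)$. Then $\Delta g=0$. A common denominator of $Q$ annihilates
$g$, so the annihilator of $g$ in $F[t]$ has a monic generator $u$. Apply
$\partial_0$ to the equation $ug=0$. According to the type of $\partial_0$,
we find that $u$ divides $du/dt$, $u(t+1)$ or $u(qt)$. In the first two cases
$u=1$. In the third case $u$ is a power of $t$, which is a unit of $\A$.
Hence $g=0$.

Thus $Q\equiv Q'\pmod I$ for some $Q'\in\A^r$, and $P-\Delta Q'$ lies in
$I\cap\A^r$.
\end{proof}

Clearing the denominators of the generators of $I$ does not in general
produce generators of $I\cap\A^r$. To find the missing ones we shall replace
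the shifts by Laurent monomials in them. Such changes of generators are used
for partial difference equations in \cite{KS}, and for two variables with
weight-dependent commutation in \cite[Lemma 2.2]{KSY}. Step~3 below is the
graph construction familiar from the computation of local cohomology of
$D$-modules \cite{Oa}.

\begin{proposition}\label{prop:torsion}
Given generators of a submodule $I\subseteq\OO^r$, one can compute generators
of the $\A$-module $I\cap\A^r$.
\end{proposition}

\begin{proof}
Clearing denominators gives a submodule $J\subseteq\PP^r$ with $\OO J=I$. An
element of $\PP^r$ lies in $I$ if and only if its class in $N=\PP^r/J$ is
annihilated by a nonzero element of $F[t]$. Hence $\A J=I\cap\A^r$ as soon as
every regular irreducible polynomial acts injectively on $N$.

We give a procedure which either confirms this condition or finds a nonzero
element of $N$ annihilated by a nonzero element of $F[t]$. In the second case
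we add a representative to $J$ and start again. This does not change $\OO J$,
and it can happen only finitely often since $\PP$ is noetherian.

\emph{Step 1: finitely many polynomials suffice.}
Apply Lemma~\ref{lem:key} to $J$ with $z=t$ and $\E=\emptyset$, obtaining a
polynomial $c$. Suppose that a regular $p$ annihilates a nonzero class with
reduced representative $u$. Part (b) of the lemma, with $u'=0$, shows that
$p\mid\tau^w(c)$ for some $w$. Since $E^w$ is invertible, the class of
$E^{-w}u$ is nonzero. It is annihilated by $\tau^{-w}(p)$, which is a regular
factor of $c$. So it is enough to examine the regular irreducible factors of
$c$. Fix one of them and call it $p$. By Lemma~\ref{lem:orbit}(b) we may
assume that $\tau^w(p)=p$ for all $w\in H_p$.

\emph{Step 2: the shifts which move $p$ are bounded.}
By Lemma~\ref{lem:orbit}(a) we can compute a basis of $\Z^b$ which extends a
basis of $H_p$. Take the corresponding Laurent monomials as the generators
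$E_1,\dots,E_b$ of the admissible algebra $\PP$. Let $\E$ index the basis
vectors outside $H_p$, and let $B$ be the subalgebra of elements of degree at
most $0$. It is generated by $F[t]$, the derivations $D_i$, and the $E^w$
with $w\in H_p$.

Apply Lemma~\ref{lem:key} again, with this $\E$ and with $z=t$, obtaining
elements $g_i$ and a polynomial $c'$. By Lemma~\ref{lem:orbit}(a), the set of
$w$ with $p\mid\tau^w(c')$ is a computable finite union of cosets of $H_p$.
The function $|w|$ is constant on each coset, so we can compute an upper
bound $m\geq0$ for it on this set.

Let $L\subseteq\PP^r$ be the set of elements of degree at most $m$. It is a
free $B$-module of finite rank. By Lemma~\ref{lem:key}(b), every element of
$N$ annihilated by $p$ lies in the $B$-submodule
\[
 N'=L/(L\cap J)\subseteq N.
\]
By Lemma~\ref{lem:key}(a), $L\cap J$ is the intersection of $L$ with the
$B$-module generated by finitely many known elements $E^wg_i$. This
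intersection takes place in a free $B$-module of finite rank. Thus we can
compute a presentation $N'=B^s/\sum_jBh_j$.

\emph{Step 3: torsion is a kernel.}
Let $W=B\langle X,Y\rangle$ be as in \eqref{eq:weyl}. It acts on the module
$N'[X]$ of polynomials with coefficients in $N'$, with $Y$ acting as $d/dX$.
This module has the presentation $W^s/(\sum_jWh_j+\sum_lWYe_l)$, where the
$e_l$ are the standard basis vectors.

Define $\phi$ to fix $F[t]$, $X$ and the $E^w$ with $w\in H_p$, and put
\[
 \phi(D_i)=D_i+\delta_i(p)X,\qquad\phi(Y)=Y+p.
\]
These $E^w$ commute with $p$ and with all $\delta_i(p)$. Furthermore,
\begin{align*}
 [\phi(D_i),\phi(Y)]&=\delta_i(p)+\delta_i(p)[X,Y]=0,\\
 [\phi(D_i),\phi(D_j)]&=\bigl(\delta_i\delta_j(p)-\delta_j\delta_i(p)\bigr)X=0.
\end{align*}
The remaining relations are clearly preserved. Hence $\phi$ is an
automorphism of $W$, whose inverse is obtained by replacing $p$ with $-p$.
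Let $W$ now act on $N'[X]$ through $\phi$. Applying $\phi^{-1}$ to the
relations above gives a presentation of this new module. By
Corollary~\ref{cor:poly}(b) we can compute generators of the kernel of $Y$ on
it.

Here $Y$ acts as $d/dX+p$. A polynomial $\sum_jn_jX^j$ lies in the kernel if
and only if $n_j=(-p)^jn_0/j!$ for all $j$. So taking constant terms maps the
kernel bijectively onto the set of elements of $N'$ annihilated by a power of
$p$. If all computed generators have constant term zero, then the kernel is
zero and $p$ acts injectively on $N$. Otherwise a nonzero constant term is an
element of $N$ of the required kind.
\end{proof}

\subsection{The algorithm}
We can now put the pieces together.

\begin{theorem}\label{thm:main}
There is an algorithm which, given generators of an arbitrary submodule
$I\subseteq\OO^r$, computes finitely many generators of the $R$-module
$\T(I)$ and a certificate for each of them.
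\end{theorem}

\begin{proof}
Put $Y=\Delta$. Put $X=t\partial_0^{-1}$ if $\partial_0$ is a shift, and
$X=t$ otherwise. For a derivation or a shift, $X$ and $Y$ satisfy
\eqref{eq:weyl}; in the case of a shift, $YX-XY=(t+1)-t$. For a $q$-shift
they satisfy \eqref{eq:qweyl}. We obtain a subalgebra
$W=R\langle X,Y\rangle$ of $\A$ as in \eqref{eq:W}. If $\partial_0$ is a
derivation, then $W=\A$. Otherwise $W$ contains $t$ and $\partial_0=Y+1$, and
every element of $\A$ is carried into $W$ by left multiplication with a
sufficiently high power of $\partial_0$.

Compute generators of $I\cap\A^r$ by Proposition~\ref{prop:torsion}. After
multiplication by units we may assume that they lie in $W^r$. Let $J$ be the
$W$-module which they generate. We claim that
\begin{equation}\label{eq:final}
 \T(I)=R^r\cap(J+YW^r).
\end{equation}
The right side is contained in the left side. Let $P\in\T(I)$. By
Lemma~\ref{lem:lattice} we have $P\in\A J+Y\A^r$, which settles the case of a
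derivation. In the other cases $\partial_0^mP\in J+YW^r$ for large $m$. Since
$\partial_0^m-1\in YW$, also $P\in J+YW^r$. This proves \eqref{eq:final}, and
Corollary~\ref{cor:poly}(a) with $B=R$ yields the generators and
certificates.
\end{proof}

\begin{corollary}\label{cor:decide}
Let $f$ be an element of a finitely presented $\OO$-module $M$. One can
compute generators of the left ideal
\[
 \T(f)=\{P\in R:Pf\in\Delta M\}.
\]
In particular, one can
\begin{enumerate}
\item decide whether $f=\Delta g$ for some $g\in M$, and find $g$ if it
exists;
\item decide whether $f$ has a nonzero telescoper, and whether it has one
which involves only a prescribed subset of $\partial_1,\dots,\partial_d$;
\item decide whether given telescopers generate $\T(f)$, and whether $\T(f)$
is $\partial$-finite.
\end{enumerate}
\end{corollary}

\begin{proof}
Adding one generator and one relation, write $M=\OO^r/I$ so that $f$ is the
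class of the first basis vector $e_1$. Then $\T(f)$ is the kernel of the map
$R\to R^r/\T(I)$, $P\mapsto Pe_1$, and can be computed by
Theorem~\ref{thm:main}. Assertion (1) is the membership test $e_1\in\T(I)$.
If $e_1$ is an $R$-linear combination of the generators of $\T(I)$, the same
combination of their certificates represents $g$. Assertions (2) and (3)
follow from Gr\"obner bases of $\T(f)$, with an elimination order in (2).
\end{proof}

The following example shows that the order of a certificate cannot be bounded
in terms of the orders and degrees of the generators of $I$. It also shows
that Proposition~\ref{prop:torsion} cannot be left out.

\begin{example}
Let $D=\partial_0$ be a derivation, let $S=\partial_1$ be the shift in
$n=x_1$, and let $m\in\Q$. The function $t^m\operatorname{Li}_n(e^t)$ is
annihilated by
\[
 L=(tD-m)S-t.
\]
Let $I=\OO L$. The classes $f_j$ of $S^j$, $j\in\Z$, form a basis of $\OO/I$
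over $F(t)$, and $Df_j=(m/t)f_j+f_{j-1}$. Consider finite sums with
$c_j\in F$ and $r_j\in F(t)$. The equation $\sum c_jf_j=D\sum r_jf_j$ reads
$r_{j+1}=c_j-dr_j/dt-(m/t)r_j$, and so it forces
\[
 r_{j+1}=\sum_{i\geq0}c_{j-i}\,(-1)^i\,m(m-1)\cdots(m-i+1)\,t^{-i}.
\]
If $m\notin\N_0$, this vanishes for large $j$ only when all $c_j$ vanish, and
thus $\T(I)=0$. If $m\in\N_0$, then $\T(I)=R$, and the unique antiderivative
of $f_0$ involves each of $f_1,\dots,f_{m+1}$.

On the other hand, $t^iL\equiv-t^{i+1}-(i+m+1)t^iS$ modulo $D\PP$. Looking at
the highest power of $t$, we see that $R\cap(\PP L+D\PP)=0$ for every $m$.
For $m\in\N_0$, merely clearing denominators would therefore lose all
telescopers.
\end{example}

\section{Stirling and Eulerian numbers}\label{sec:stir}

\subsection{Linear relations}
The unsigned Stirling numbers of the first kind, the Stirling numbers of the
second kind and the Eulerian numbers satisfy
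\begin{equation}\label{eq:tri}
 Z(n+1,k)=u\,Z(n,k)+v\,Z(n,k-1),\qquad Z(0,k)=\delta_{k,0},
\end{equation}
with $(u,v)=(n,1)$, $(k,1)$ and $(k+1,n+1-k)$, respectively \cite{GKP}. Let
$Z$ be one of these three arrays.

Corollary~\ref{cor:decide} concerns a module given by generators and
relations. For its negative answers to be statements about the numbers
themselves, we must know that no relation has been overlooked. Say that an
identity holds \emph{eventually} if, for each sufficiently large $k$, it holds
for all sufficiently large $n$.

\begin{proposition}\label{prop:rel}
Every relation $\sum_{i,j}r_{ij}(n,k)Z(n+i,k+j)=0$ with finitely many
coefficients $r_{ij}\in\mathbb C(n,k)$ which holds eventually is a
$\mathbb C(n,k)$-linear combination of translates of the recurrence
\eqref{eq:tri}.
\end{proposition}

\begin{proof}
Subtracting multiples of translates of \eqref{eq:tri}, we reduce the relation
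to its lowest row, say $\sum_jr_j(n,k)Z(n+i,k+j)=0$. Suppose that some $r_j$
is nonzero. Fix a large $k$ for which every nonzero $r_j$ specializes to a
nonzero rational function of $n$. For fixed $k\geq1$ and $n\to\infty$, the
three arrays have the classical asymptotics
\[
 \frac{(n-1)!\,(\log n)^{k-1}}{(k-1)!},\qquad\frac{k^n}{k!},\qquad(k+1)^n.
\]
Up to a nonzero constant and an integer power of $n$, the $j$-th nonzero term
of the relation is therefore asymptotic to $n!\,(\log n)^{k+j-1}$, $(k+j)^n$
or $(k+j+1)^n$. No two terms have the same order of growth. So one of them
dominates the others, which is a contradiction.
\end{proof}

\subsection{Summation of Stirling terms}
Let all $\partial_i$ be shifts. Let $h$ be a hypergeometric term in $t$ and
$\bx$, given by its nonzero rational shift quotients. Let $\ell$ and $\ell'$
be affine forms in these variables with integer coefficients and linearly
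independent linear parts. A \emph{Stirling term} of type $(h,Z,\ell,\ell')$
is a finite sum
\begin{equation}\label{eq:term}
 f=h\sum_{i,j}r_{ij}\,Z(\ell+i,\ell'+j),\qquad r_{ij}\in F(t).
\end{equation}
Two such sums are identified if they differ by an $F(t)$-linear combination
of translates of \eqref{eq:tri}, multiplied by $h$. The field $F(t)$ is a
purely transcendental extension of $C(\ell,\ell')$. Comparing coefficients in
the additional variables and parameters, we see from
Proposition~\ref{prop:rel} that this identification accounts for all linear
relations among the numbers in \eqref{eq:term}.

\begin{theorem}\label{thm:stir}
It is decidable whether a Stirling term has an antidifference in $t$ of the
same type. One can compute generators of the ideal of all its telescopers,
with certificates of the same type.
\end{theorem}

\begin{proof}
The Stirling terms of a given type form an $\OO$-module $M$. The linear parts
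of $\ell$ and $\ell'$ define a homomorphism $\Z^{d+1}\to\Z^2$, whose image
$\Lambda$ has finite index. Hence $M$ is generated by the terms
$hZ(\ell+i,\ell'+j)$, where $(i,j)$ runs through representatives of
$\Z^2/\Lambda$.

There are two kinds of relations. For each $w$ in a basis of the kernel of
the homomorphism, $\partial^w$ multiplies every generator by the
corresponding shift quotient of $h$. Modulo these relations we obtain the
$F(t)$-vector space whose basis consists of all symbols $hZ(\ell+i,\ell'+j)$.
It remains to impose \eqref{eq:tri} once for each class in $\Z^2/\Lambda$,
since the other translates follow by applying shifts. This is a finite
presentation of $M$, and Corollary~\ref{cor:decide} applies.
\end{proof}

In the simplest case the answer can be written down for all $h$ at once.

\begin{example}
Let $S(n,k)$ be the Stirling numbers of the second kind, let $t=k$, and let
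$h$ be hypergeometric. We claim that $hS(n,k)$ has an antidifference of its
own type if and only if $h(k+1)/h(k)=-k$.

Let $M_i$ be the $F(k)$-span of the terms $hS(n-i,k+j)$, $j\in\Z$. These
terms are linearly independent by the proof of Proposition~\ref{prop:rel},
so $M_i/\Delta M_i$ is identified with $F(k)h$. The module $M$ is the
increasing union of the $M_i$. By \eqref{eq:tri}, the class of $hS(n,k)$ in
$M_i/\Delta M_i$ is $\Theta^ih$, where
\[
 (\Theta g)(k)=kg(k)+g(k+1).
\]
Thus an antidifference exists if and only if $\Theta^ih=0$ for some $i$.
Suppose that the least such $i$ is at least $2$, and write
$\Theta^{i-2}h=\rho\,\Theta^{i-1}h$ with $\rho\in F(k)$. Applying $\Theta$
gives $\rho(k)-\rho(k+1)=1/k$, which has no rational solution. Hence the
condition is $\Theta h=0$, as claimed. Up to a factor free of $k$, the only
summation of this form is therefore
\[
 \sum_{k=1}^m(-1)^k(k-1)!\,S(n,k)=(-1)^mm!\,S(n-1,m)\qquad(n\geq2).
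\]
\end{example}

\begin{remark}
For a product of several non-holonomic factors, the closure algorithm of
\cite[Section 3]{CKS} produces an annihilating ideal $I$, and
Theorem~\ref{thm:main} then yields every telescoper which follows from $I$.
Whether $I$ is the full annihilator of the product is a separate question,
which we do not address.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} S.~A. Abramov, \emph{When does Zeilberger's algorithm succeed?},
Adv. in Appl. Math. \textbf{30} (2003), 424--441.

\bibitem{BCLS} A.~Bostan, F.~Chyzak, P.~Lairez and B.~Salvy,
\emph{Generalized Hermite reduction, creative telescoping and definite
integration of D-finite functions}, Proc. ISSAC 2018, ACM, 2018.

\bibitem{Br} H.~Brochet, \emph{Computing a holonomic submodule of the partial
Weyl closure}, arXiv:2602.06209.

\bibitem{BS} H.~Brochet and B.~Salvy, \emph{Reduction-based creative
telescoping for definite summation of D-finite functions}, arXiv:2307.07216.

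\bibitem{BGV} J.~L. Bueso, J.~G\'omez-Torrecillas and A.~Verschoren,
\emph{Algorithmic Methods in Non-Commutative Algebra}, Kluwer, Dordrecht,
2003.

\bibitem{CCFFL} S.~Chen, F.~Chyzak, R.~Feng, G.~Fu and Z.~Li, \emph{On the
existence of telescopers for mixed hypergeometric terms}, J. Symbolic Comput.
\textbf{68} (2015), 1--26.

\bibitem{CK} S.~Chen and M.~Kauers, \emph{Some open problems related to
creative telescoping}, J. Syst. Sci. Complex. \textbf{30} (2017), 154--172;
arXiv:1609.03768.

\bibitem{CKK} S.~Chen, M.~Kauers and C.~Koutschan, \emph{A generalized
Apagodu--Zeilberger algorithm}, Proc. ISSAC 2014, ACM, 2014; arXiv:1402.2409.

\bibitem{Ch} F.~Chyzak, \emph{An extension of Zeilberger's fast algorithm to
general holonomic functions}, Discrete Math. \textbf{217} (2000), 115--134.

\bibitem{CKS} F.~Chyzak, M.~Kauers and B.~Salvy, \emph{A non-holonomic
systems approach to special function identities}, Proc. ISSAC 2009, ACM,
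2009; arXiv:0904.2761.

\bibitem{CS} F.~Chyzak and B.~Salvy, \emph{Non-commutative elimination in Ore
algebras proves multivariate identities}, J. Symbolic Comput. \textbf{26}
(1998), 187--227.

\bibitem{Du} L.~Du, \emph{On the existence of telescopers for P-recursive
sequences}, arXiv:2311.06065.

\bibitem{GTZ} P.~Gianni, B.~Trager and G.~Zacharias, \emph{Gr\"obner bases
and primary decomposition of polynomial ideals}, J. Symbolic Comput.
\textbf{6} (1988), 149--167.

\bibitem{Go} R.~W. Gosper, Jr., \emph{Decision procedure for indefinite
hypergeometric summation}, Proc. Natl. Acad. Sci. USA \textbf{75} (1978),
40--42.

\bibitem{GKP} R.~L. Graham, D.~E. Knuth and O.~Patashnik, \emph{Concrete
Mathematics}, 2nd ed., Addison-Wesley, Reading, MA, 1994.

\bibitem{Gr} D.~Grigoriev, \emph{Testing shift-equivalence of polynomials by
deterministic, probabilistic and quantum machines}, Theoret. Comput. Sci.
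\textbf{180} (1997), 217--228.

\bibitem{Ka} M.~Kauers, \emph{Summation algorithms for Stirling number
identities}, J. Symbolic Comput. \textbf{42} (2007), 948--970.

\bibitem{KS} M.~Kauers and C.~Schneider, \emph{Partial denominator bounds for
partial linear difference equations}, Proc. ISSAC 2010, ACM, 2010.

\bibitem{Kr} H.~Kredel, \emph{Solvable Polynomial Rings}, Shaker, Aachen,
1993.

\bibitem{KSY} J.~K\"ustner, M.~J. Schlosser and M.~Yoo, \emph{Lattice paths
and negatively indexed weight-dependent binomial coefficients}, arXiv
preprint, 2022.

\bibitem{Oa} T.~Oaku, \emph{Algorithms for $b$-functions, restrictions, and
algebraic local cohomology groups of $D$-modules}, Adv. in Appl. Math.
\textbf{19} (1997), 61--105.

\bibitem{OT} T.~Oaku and N.~Takayama, \emph{Algorithms for
$D$-modules---restriction, tensor product, localization, and local cohomology
groups}, J. Pure Appl. Algebra \textbf{156} (2001), 267--308.

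\bibitem{Ts} H.~Tsai, \emph{Algorithms for Algebraic Analysis}, Ph.D. thesis,
University of California, Berkeley, 2000.

\bibitem{Ze} D.~Zeilberger, \emph{The method of creative telescoping},
J. Symbolic Comput. \textbf{11} (1991), 195--204.

\bibitem{Zh} Y.~Zhang, \emph{Contraction of Ore ideals with applications},
Proc. ISSAC 2016, ACM, 2016; arXiv:1511.07922.

\end{thebibliography}

\end{document}
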